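\documentclass[11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\High}{\mathrm{High}}

\title{Deterministic Selection in Constant Space,\\ and Optimal Selection in Few Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantile sketches were invented in order to find the median of a read-only input with little memory.
We prove two results on that problem in the comparison model.
First, a deterministic algorithm with $O(1)$ words of memory finds the median of $n$ items in $O(n\log n\log\log n)$ time.
The best previous bound we know of, from the 1990s, is $O(n^{1+\gamma})$ for fixed $\gamma>0$.
The same algorithm finds an approximate median in linear time, and it can be run on a stream in polylogarithmically many passes.
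Second, for every fixed $P$, deterministic selection in $P$ passes has space complexity $\Theta(n^{1/P}\log^{1-1/P}n)$.
This closes the gap left by Munro and Paterson in 1978.
The algorithm rests on a hierarchy of compactors in which a whole level is described by one short seed, whose quality can be certified by looking at three items at a time.
\end{abstract}

\section{Introduction}
Let $x_0,\ldots,x_{n-1}$ be items from an ordered universe, and let $R(x)$ count the items that are at most $x$.
We take the items to be distinct, since ties can be broken by position.
A quantile sketch reads the items once and estimates $R$.
Such a sketch first appeared as a subroutine in the work of Munro and Paterson \cite{MP}, whose goal was the following.

\begin{definition} The selection problem:
Given read-only access to the items and an integer $1\le r\le n$, find the item $x$ with $R(x)=r$.
The median is the case $r=\lceil n/2\rceil$.
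\end{definition}

\begin{definition} The $\eps$-approximate selection problem:
In the same setting, find an item $x$ with $|R(x)-r|<\eps n$.
For $\eps=1/n$ this is the selection problem.
\end{definition}

For one pass, the price of determinism is understood.
Karnin, Lang and Liberty \cite{KLL} solve the approximate problem with failure probability $\delta$ while storing $O((1/\eps)\log\log(1/\delta))$ items.
A deterministic algorithm needs $\Theta((1/\eps)\log(\eps n))$ items \cite{GK,CV}, which is $\Theta(\log n)$ even for constant $\eps$.
We ask what becomes of this logarithm when the input can be read again.
For selection, no fixed number of passes removes the logarithmic penalty, while polylogarithmically many passes bring the space down to a constant.

\subsection{Related Work}
Munro and Paterson \cite{MP} showed that $P$ passes and $O(n^{1/P}\log^{2-2/P}n)$ stored items suffice for deterministic selection, and that $\Omega(n^{1/P})$ items are necessary.
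Substituting the sketch of Greenwald and Khanna \cite{GK} for theirs lowers the upper bound to $O(n^{1/P}\log^{1-1/P}n)$.
To our knowledge, it remained open whether any logarithmic factor is needed.

A second line of work asks for the best running time in a given amount of memory.
Frederickson \cite{Fred} obtained time $O(n\log^* n+n\log n/\log s)$ with $s=\Omega(\log^2n)$ words.
Raman and Ramnath \cite{RR} obtained $O(sn^{1+1/s}\log n)$ with $O(s)$ words, which is near linear when $s$ is about $\log n$.
With $O(1)$ words, Munro and Raman \cite{MR} gave time $O(n^{1+\gamma})$ for every fixed $\gamma>0$.
We know of no faster deterministic comparison based algorithm in constant space.
Near-linear time was known with randomness \cite{MR,Chan}, and for integer items whose bits may be inspected \cite{CMR}.
Recent progress on one-pass sketches concerns integer universes \cite{GSW}, relative error \cite{DV} and deletions \cite{BKMNS}.

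\paragraph{Model:}
Items can only be copied and compared.
A word holds one item or $O(\log n)$ bits, and arithmetic on such integers, including division and shifts, takes unit time.
With \emph{random access}, any $x_t$ can be read in unit time.
In the \emph{streaming} model the input is read in passes, always in the same order.
Our lower bounds charge only for stored items, and leave all other memory and computation free.
Logarithms are to base $2$.

\paragraph{Lower bounds:}
Chan \cite{Chan} proved that with $O(1)$ words, finding the median takes $\Omega(n\log\log n)$ time, even with random access and randomness.
For one pass, Hung and Ting \cite{HT} gave the first deterministic space bound that is superlinear in $1/\eps$, and Cormode and Vesel\'y \cite{CV} gave the tight one.

\subsection{Main Contribution}
The sketches of \cite{MP,KLL} are hierarchies of compactors.
A compactor sorts a buffer and forwards every other item to the level above.
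The survivors depend on the data, so a deterministic hierarchy must remember items, or pointers to items, at each of its logarithmically many levels.
Random sampling needs almost no memory, but it comes with no guarantee for a particular choice of coins.

Our compactors choose survivors by \emph{position}, and all compactions in a level use the \emph{same} short seed.
A level then occupies no memory beyond its seed, since any of its entries can be recomputed from the input.
A fixed seed may be poor in many places, but only its total error matters.
We bound that total by a score which is a sum over triples of nearby items.
The score can be computed in constant space, so a good seed can be found deterministically and frozen before the next level is built.
Level $i$ keeps one position out of $i+1$.
There are thus $O(\log n/\log\log n)$ levels, each with a seed of $O(\log\log n)$ bits, and the entire hierarchy fits in $O(1)$ words.
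This gives Theorems~\ref{thm:time} and~\ref{thm:passes}; see Table~\ref{tab}.

Several ingredients are borrowed.
Fixing hash functions one at a time, after testing each against the input, is Nisan's method for proving $\mathrm{RL}\subseteq\mathrm{SC}$ \cite{Nisan}.
We search the seeds by halving as in Luby \cite{Luby}, and shorten them by working modulo a small prime as in \cite{FKS}.
The score is a Cram\'er--von Mises statistic.
Letting the compactors grow with their height follows \cite{KLL}.

Our second contribution is the lower bound for $P$ passes, Theorems~\ref{thm:lb} and~\ref{thm:tight}.
For example, two deterministic passes need $\Theta(\sqrt{n\log n})$ items.
The one-pass adversary of \cite{CV} cannot simply be repeated, because the algorithm learns a great deal about the order of the remaining candidates.
We run it separately on many stretches of the input and nest the results.
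The candidates then form blocks that have never been compared with one another, which is enough to attack the next pass.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|c|}\hline
 & Words & Time & Deterministic & Comparison based\\ \hline
Frederickson \cite{Fred} & $\log^2 n$ & $n\log n/\log\log n$ & Yes & Yes\\ \hline
Raman, Ramnath \cite{RR} & $\log n$ & $n\log^2 n$ & Yes & Yes\\ \hline
Munro, Raman \cite{MR} & $1$ & $n^{1+\gamma}$ & Yes & Yes\\ \hline
Munro, Raman \cite{MR}; Chan \cite{Chan} & $1$ & $n\log\log n$ & No & Yes\\ \hline
Chan, Munro, Raman \cite{CMR} & $1$ & $n\log^2 n$ & Yes & No\\ \hline
This paper & $1$ & $n\log n\log\log n$ & Yes & Yes\\ \hline
\end{tabular}
\caption{Selection with random access to a read-only input. Constant factors are suppressed, and the randomized bound is on expected time.}
\label{tab}
\end{table}

\section{Algorithm and Analysis}\label{sec:alg}
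The algorithm keeps two filters, initially $-\infty$ and $+\infty$, with the wanted item strictly between them.
The items strictly between the filters are \emph{live}.
A \emph{pivot} is a live item that has at most three quarters of the live items on each side of it.
Computing the rank of a pivot either ends the search or lets the pivot replace a filter.
So the task is to find a pivot.

\subsection{A Compactor with a Shared Seed}
Let $Y$ be an array with cells $0,\ldots,\ell-1$, of which $m$ hold distinct items and the rest are blank.
Cells beyond the end count as blank.
Write $R_Y(x)$ for the number of items in $Y$ that are at most $x$.
Fix integers $b\ge2$ and $2\le k\le m$, and set
\[
D=\lceil k\ell/m\rceil,\qquad X=C_0\,kb^2\lceil\log D\rceil ,
\]
where the integer $C_0$ is a sufficiently large absolute constant.
A \emph{seed} is a triple $\sigma=(p,\alpha,\beta)$ with $p$ a prime in $(X,2X]$ and $0\le\alpha,\beta<p$.
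It defines the compacted array $Y'$, of length $\lceil\ell/b\rceil$, by
\[
Y'[u]=Y[\,bu+g_\sigma(u)\,],\qquad g_\sigma(u)=\big((\alpha u+\beta)\bmod p\big)\bmod b .
\]
Thus one cell survives from each chunk of $b$ consecutive cells.
Put $w_t=w_t(\sigma)=b-1$ if cell $t$ survives, and $w_t=-1$ otherwise. Then
\begin{equation}\label{eq:err}
bR_{Y'}(x)-R_Y(x)=\sum_{t:\;Y[t]\le x}w_t ,
\end{equation}
where the sum is over nonblank cells.

To control this error, cut $Y$ into windows of $D$ consecutive cells.
In each window, split the nonblank cells from left to right into \emph{groups} of $k$, the last of which may be smaller.
There are at most $m/k+1$ windows, so the number of groups is $G\le 2m/k+1\le3m/k$.
For a cell $v$ in a group $\Gamma$, define the local error $e_v$, and from it the \emph{score} of the seed:
\[
e_v=\sum_{t\in\Gamma:\;Y[t]\le Y[v]}w_t,\qquad \Phi(\sigma)=\sum_\Gamma\sum_{v\in\Gamma}e_v^2 .
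\]
Call $\sigma$ \emph{good} if $\Phi(\sigma)\le2mkb^2$.

\begin{lemma}\label{lem:good}
If $\sigma$ is good, then $|bR_{Y'}(x)-R_Y(x)|\le 6bm/k^{1/3}$ for all $x$.
\end{lemma}
\begin{proof}
Fix a group $\Gamma$ and let $\Delta_\Gamma=\max_{v\in\Gamma}|e_v|$.
List the values $e_v$ in increasing order of $Y[v]$, preceded by a $0$.
Consecutive terms differ by at most $b$.
Hence the term attaining $\Delta_\Gamma$ and the $\lfloor\Delta_\Gamma/2b\rfloor$ terms before it all have absolute value at least $\Delta_\Gamma/2$.
This gives $\sum_{v\in\Gamma}e_v^2\ge\Delta_\Gamma^3/8b$.
The contribution of $\Gamma$ to Equation~\ref{eq:err} is either $0$ or one of its values $e_v$.
By H\"older's inequality, the total is at most
\[
\sum_\Gamma\Delta_\Gamma\le G^{2/3}\Big(\sum_\Gamma\Delta_\Gamma^3\Big)^{1/3}
\le(3m/k)^{2/3}(16mkb^3)^{1/3}\le 6bm/k^{1/3}. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:avg}
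The average of $\Phi(\sigma)$ over all seeds is at most $2mkb^2$.
\end{lemma}
\begin{proof}
Draw $\sigma$ uniformly from the set of seeds.
Given $p$, the value $(\alpha u+\beta)\bmod p$ is uniform, so $|\E[w_t\mid p]|\le b/X$.
We claim that $\E[w_tw_{t'}]\le1/k$ for distinct cells $t,t'$ of one group.
Let $u=\lfloor t/b\rfloor$ and $u'=\lfloor t'/b\rfloor$.

If $u=u'$, at most one of the two cells survives.
Then $w_tw_{t'}=-1-w_t-w_{t'}$, whose expectation is at most $-1+2b/X\le0$.

Otherwise $0<|u-u'|<D$.
Given a prime $p$ that does not divide $u-u'$, the variables $w_t$ and $w_{t'}$ are independent.
At most $\log D/\log X$ primes larger than $X$ divide $u-u'$.
By Chebyshev's estimates there are $\Omega(X/\log X)$ primes in $(X,2X]$, and each occurs in between $X^2$ and $4X^2$ seeds.
So $p$ divides $u-u'$ with probability $O(\log D/X)$.
Since $|w_tw_{t'}|\le b^2$, we get $\E[w_tw_{t'}]\le b^2/X^2+O(b^2\log D/X)\le1/k$ when $C_0$ is large.

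Each $e_v$ is a sum over a set of at most $k$ cells that does not depend on $\sigma$.
Therefore $\E[e_v^2]\le kb^2+k\le2kb^2$. Summing over the $m$ nonblank cells completes the proof.
\end{proof}

\subsection{The Hierarchy}
From now on $m$ is the number of live items.
Let $Y_0$ be the input with every other item replaced by a blank.
For $i\ge1$ set
\[
b_i=i+1,\qquad \eta_i=\frac1{8i(i+1)},\qquad k_i=(6b_i/\eta_i)^3=O(i^9),
\]
and note that $\sum_i\eta_i=1/8$.
Let $\ell_i$ be the length of $Y_i$ and $m_i$ the number of its items.
As long as $m_{i-1}\ge k_i$, obtain $Y_i$ by compacting $Y_{i-1}$ with parameters $b_i,k_i$ and a good seed.
Lemma~\ref{lem:good} gives
\begin{equation}\label{eq:level}
|b_iR_{Y_i}(x)-R_{Y_{i-1}}(x)|\le\eta_im_{i-1}\quad\text{for all }x,
\qquad\text{and so}\qquad |b_im_i-m_{i-1}|\le\eta_im_{i-1}.
\end{equation}
In particular $m_i\ge1$, and $\frac78m\le(i+1)!\,m_i\le e^{1/8}m$.
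Also $\ell_i=\lceil n/(i+1)!\rceil$.
Every level therefore satisfies
\begin{equation}\label{eq:sizes}
(i+1)!\le2m,\qquad m_i\le\frac{2m}{(i+1)!},\qquad \ell_i\le\frac{3n}{(i+1)!},\qquad \frac{\ell_i}{m_i}\le\frac{4n}{m}.
\end{equation}
The construction stops at a level $H=O(\log n/\log\log n)$ with $m_H<k_{H+1}$.

\begin{lemma}\label{lem:pivot}
The median of the items in $Y_H$ is a pivot.
\end{lemma}
\begin{proof}
By Equation~\ref{eq:level}, for every $x$,
\[
\left|\frac{R_{Y_i}(x)}{m_i}-\frac{R_{Y_{i-1}}(x)}{m_{i-1}}\right|
\le\frac{|b_iR_{Y_i}(x)-R_{Y_{i-1}}(x)|}{m_{i-1}}+\frac{R_{Y_i}(x)}{m_i}\left|1-\frac{b_im_i}{m_{i-1}}\right|\le2\eta_i .
\]
Summing over $i$ gives $|R_{Y_H}(x)/m_H-R_{Y_0}(x)/m|\le1/4$.
The median $z$ of $Y_H$ has at most half of the items of $Y_H$ on each side.
Apply the last inequality to $z$ and, if there is one, to the largest live item below $z$.
\end{proof}

\section{Finding the Seeds in Constant Space}\label{sec:impl}
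The arrays $Y_i$ are never written down.
We store only their seeds.
Put $\lambda=\log(4n/m)$.
By Equation~\ref{eq:sizes}, the parameter $X$ used to build $Y_i$ is
\[
X_i\le(i+1)^{O(1)}\lambda\le\log^{O(1)}n .
\]
So each seed has $O(\log\log n)$ bits, and all $H$ seeds together have $O(\log n)$ bits.
We pack them into $O(1)$ words, in fields of equal width.

Lemma~\ref{lem:avg} shows that a good seed exists.
To find one, order the seeds lexicographically and let $J$ be an interval of this order.
Expanding the squares in the score gives
\begin{equation}\label{eq:triples}
\sum_{\sigma\in J}\Phi(\sigma)=\sum_\Gamma\ \sum_{\substack{v,t,t'\in\Gamma\\ Y[t]\le Y[v],\ Y[t']\le Y[v]}}c_J(t,t'),
\qquad c_J(t,t')=\sum_{\sigma\in J}w_t(\sigma)\,w_{t'}(\sigma).
\end{equation}
The number $c_J(t,t')$ does not depend on the items.
It can be computed in $O(X^3)$ time and $O(1)$ words by running through the seeds, testing primality by trial division.
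All the integers involved have $O(\log n)$ bits.

Start with $J$ equal to the set of all seeds.
Split $J$ into two nearly equal intervals, evaluate Equation~\ref{eq:triples} on both, and keep the one with the smaller average score.
The average never increases.
After $O(\log X)$ evaluations a single seed remains, and it is good.

\begin{theorem}\label{thm:time}
For every $\eps\in[1/n,1/2]$, a deterministic comparison based algorithm with random access solves $\eps$-approximate selection in $O(n\log(1/\eps)\log\log(4/\eps))$ time using $O(1)$ words.
In particular, exact selection takes $O(n\log n\log\log n)$ time and $O(1)$ words.
\end{theorem}
\begin{proof}
To read $Y_i[u]$, replace $u$ by $b_ju+g_{\sigma_j}(u)$ for $j=i,\ldots,1$, where $\sigma_j$ is the seed of level $j$.
The cell is blank if $u\ge n$ or if $x_u$ is not between the filters, and otherwise it holds $x_u$.
This takes $O(i+1)$ time.

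Consider one evaluation of Equation~\ref{eq:triples} for $Y=Y_{i-1}$.
The groups occupy disjoint intervals of cells, which a left to right scan finds one after another.
For each group we run three nested loops over its interval, entering an inner loop only at a nonblank cell.
This reads $O(k_i^2\ell_{i-1})$ cells in all and meets at most $k_i^2m_{i-1}$ triples.
By Equation~\ref{eq:sizes} the time is
\[
O\big(i\,k_i^2\ell_{i-1}+k_i^2m_{i-1}X_i^3\big)\le\frac{(i+1)^{O(1)}}{i!}\,(n+m\lambda^3)\le\frac{(i+1)^{O(1)}}{i!}\,n ,
\]
because $m\log^3(4n/m)=O(n)$.
Level $i$ needs $O(\log(i+1)+\log\lambda)$ evaluations, and one more scan to count $m_i$.
Since $\sum_i(i+1)^{O(1)}/i!$ converges, the whole hierarchy is built in $O(n\log\lambda)$ time.
We find the median of $Y_H$ by ranking each of its items with a scan of $Y_H$, in $O(k_{H+1}\ell_H(H+1))=O(n)$ time.
By Lemma~\ref{lem:pivot} it is a pivot.

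One scan of the input ranks the pivot.
If its rank is $r$ we are done.
Otherwise it replaces a filter, $m$ drops to at most $3m/4$, and we discard the seeds.
Once $m\le\eps n$, any live item is a correct answer.
There are $O(\log(1/\eps))$ rounds, and $\lambda\le\log(4/\eps)$ in each of them.
\end{proof}

Random access was used only for speed.

\begin{theorem}\label{thm:passes}
A deterministic comparison based streaming algorithm solves the selection problem in $\log^{O(1)}n$ passes, holding $O(1)$ items and $O(\log n)$ further bits.
\end{theorem}
\begin{proof}
Compaction preserves the order of cells.
From the position of an arriving item and the seeds, we can tell whether it survives to $Y_i$ and which cell it occupies there.
So one pass over the input provides one pass over $Y_i$.

To evaluate Equation~\ref{eq:triples}, make one pass for each triple $(a,a',a'')\in\{1,\ldots,k\}^3$.
In each group, this pass retains the items in places $a,a',a''$ of the group, if they exist, together with their cell numbers.
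It compares them, adds the corresponding term to a running total, and drops them.
An evaluation thus takes $k^3$ passes.
The median of $Y_H$ takes $O(k_{H+1})$ passes, fetching and ranking one item at a time.
The numbers $k_i$ and $H$, the number of evaluations per level, and the number of rounds are all polylogarithmic.
\end{proof}

\section{Tightness for a Fixed Number of Passes}\label{sec:lb}
Fix a deterministic algorithm that makes $P$ passes and holds at most $S$ items at any time, counting the one being read.
It only has to name the position of the median.
We use one fact repeatedly.
Changing the relative order of pairs of items that are never in memory together does not change the execution.

\begin{definition}
Let $T$ be even. A $(T,B)$-configuration is a partition of the positions into sets $\Low$, $\High$ and \emph{blocks} $A_1,\ldots,A_T$, with a linear order on the items of each set.
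Each block has $B$ positions, $A_j$ precedes $A_{j+1}$ in the stream, and $|\Low|=\lceil n/2\rceil-TB/2$.
An input \emph{conforms} if it respects these orders and puts every block above $\Low$ and below $\High$.
The configuration \emph{survives} $i$ passes if all conforming inputs have the same execution in those passes, ending with no block item in memory.
\end{definition}

The blocks of a conforming input may interleave arbitrarily.
Suppose a configuration with $B\ge2S$ has survived so far, and consider the next pass.
Let $U$ be a union of consecutive blocks that does not include $A_T$.
Its \emph{stretch} runs from the arrival of its first item until just before the first item of the next block arrives.
We call $U$ \emph{isolated} if every item in memory at the start of the stretch has been fixed to lie below all of $U$ or above all of $U$.
The execution during the stretch then depends only on the order within $U$.
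A \emph{gap} of $U$ is a set of items, consecutive in that order, none of which is in memory at the end of the stretch.

The next lemma is the construction of Cormode and Vesel\'y \cite{CV}, with blocks in place of fresh items.

\begin{lemma}\label{lem:gap}
Let $U$ be an isolated union of $2^h$ consecutive blocks.
There is an order on $U$, extending the orders of its blocks, whose largest gap has size
\[
g\ge\frac{h}{24(s+h)}\,|U| ,
\]
where $s\ge1$ is the largest number of items of $U$ in memory at one time during the stretch.
\end{lemma}
\begin{proof}
For $h=0$ there is nothing to prove.
Note that the largest gap is never empty, as $B>S$.
For $h\ge1$ let $U'$ and $U''$ be the first and second halves of $U$.
Apply the lemma to $U'$ and write its order as $L'<I'<K'$, with $I'$ a largest gap.
Place all of $U''$ between $I'$ and $K'$.
Then $U''$ is isolated, and the lemma gives an order $L''<I''<K''$ with $I''$ a largest gap.
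Let $s',s''$ be the values of $s$ for the two halves.
Now order $U$ as
\[
L'<L''<I'<I''<K''<K' .
\]
This moves $I'$ only past items of $U''$, so the execution is unchanged.
The set $I'\cup I''$ is a gap of $U$, and therefore $g\ge|I'|+|I''|$.

Let $q$ be the number of items of $U'$ in memory at the end of the stretch of $U$.
They were held throughout the stretch of $U''$, so $s''\le s-q$. Also $s'\le s$.
Removing these $q$ items cuts $L'$, $I'$ and $K'$ into at most $q+3$ gaps.
Since $q\le S\le|U|/4$, we get $g\ge|U|/(4(q+3))$.

Put $y=s+h$ and suppose that $g/|U|<h/24y$.
Then $q>6y/h-3\ge3y/h$.
As $q<y$, this forces $h>3$.
Moreover $s'+h-1\le y$ and $s''+h-1\le y-q<y(h-3)/h$.
The induction hypothesis yields
\[
\frac g{|U|}\ge\frac{h-1}{48y}\left(1+\frac h{h-3}\right)=\frac1{24y}\cdot\frac{(h-1)(2h-3)}{2(h-3)}\ge\frac h{24y},
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:pass}
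Let $1\le h\le S$, let $T=2^{h+1}T'$ with $T'$ even, let $B\ge2S$, and let $1\le B'\le h2^hB/48S$.
If a $(T,B)$-configuration survives $i$ passes, then some $(T',B')$-configuration survives $i+1$ passes.
\end{lemma}
\begin{proof}
Divide the first $T/2$ blocks into unions $U_1,\ldots,U_{T'}$ of $2^h$ consecutive blocks each.
Let $W$ be the union of the remaining blocks.
Apply Lemma~\ref{lem:gap} to $U_1,U_2,\ldots$ in turn.
It gives an order $L_j<I_j<K_j$ on $U_j$, where $I_j$ consists of the lowest $B'$ items of the largest gap.
We then place $U_{j+1}$ above $L_1,\ldots,L_j$ and below $K_1,\ldots,K_j$.
This isolates it, because $I_1,\ldots,I_j$ have left memory.

Order $W$ block after block, and split it as $L_W<K_W$ so that
\[
|L_W|+\sum_j|L_j|=(TB-T'B')/2 .
\]
This is possible since $\sum_j|L_j|\le TB/2-T'B'$ and $|W|=TB/2$.
The new blocks are $I_1,\ldots,I_{T'}$, and the new low and high sets are
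\[
\Low<L_1<\cdots<L_{T'}<L_W\qquad\text{and}\qquad K_W<K_{T'}<\cdots<K_1<\High .
\]
The low set has the required size.
An input that conforms to the new configuration conforms to the old one, so its first $i$ passes are determined.
The only pairs whose order is still free lie in two different sets $I_j$.
Such pairs are never in memory together in pass $i+1$, and no item of any $I_j$ is in memory when that pass ends.
\end{proof}

\begin{theorem}\label{thm:lb}
Suppose a deterministic comparison based algorithm finds the median of $n$ items in $P$ passes while holding at most $S$ items.
Then for every integer $h\ge1$ with $h2^h\le S$,
\begin{equation}\label{eq:lb}
n<4S\,(98S/h)^{P-1}.
\end{equation}
Consequently $S=\Omega\big(n^{1/P}((\log n)/P)^{1-1/P}\big)$, with an absolute constant.
\end{theorem}
\begin{proof}
Set $T_P=2$ and $B_P=2S$. For $i<P$ set
\[
T_i=2^{h+1}T_{i+1},\qquad B_i=\lceil48SB_{i+1}/(h2^h)\rceil .
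\]
Since $h2^h\le S$, we have $B_i\ge2S$ and $T_iB_i\le(98S/h)\,T_{i+1}B_{i+1}$.
If Equation~\ref{eq:lb} fails then $n\ge T_1B_1$.
So a $(T_1,B_1)$-configuration exists, and it survives zero passes.
By Lemma~\ref{lem:pass}, a $(2,B)$-configuration with $B=2S$ survives $P-1$ passes.

Let its blocks be $a_1<\cdots<a_B$ and $a'_1<\cdots<a'_B$.
The median is the item of rank $B$ in their union.
The last pass is the same on all conforming inputs until the second block begins, and at that moment some $a_j$ is not in memory.
Take a conforming input in which the union begins
\[
a_1<\cdots<a_{j-1}<a'_1<\cdots<a'_{B-j}<a_j<a'_{B-j+1},
\]
and a second input in which these last two items are exchanged in the order.
The two inputs have the same execution and different medians.
The algorithm errs on one of them, which proves Equation~\ref{eq:lb}.

Clearly $S\ge2$. Taking $h=1$ gives $S>n^{1/P}/98$.
Taking $h=\max\{1,\lfloor\frac12\log S\rfloor\}$, which is therefore $\Omega((\log n)/P)$, gives $S>n^{1/P}h^{1-1/P}/98$.
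\end{proof}

The adversary makes few choices.
Because of this, the bound extends to randomized algorithms, where it shows that the $\log\log(1/\delta)$ factor of \cite{KLL} also persists over several passes.
Below, space is the largest number of items held, over all inputs and coins.

\begin{theorem}\label{thm:tight}
Fix $P\ge1$. Let $0\le\delta\le2^{-\log^2n}$ and $\Lambda=\min\{\log n,\log\log(1/\delta)\}$, with $\Lambda=\log n$ for deterministic algorithms.
The space complexity of comparison based selection in $P$ passes with failure probability $\delta$ is
\[
\Theta\big(n^{1/P}\Lambda^{1-1/P}\big).
\]
\end{theorem}
\begin{proof}
The upper bound is the standard use of a sketch, as in \cite{MP}.
On a stream of $m\le n$ items, a quantile sketch returns an item within $\eps m$ of any requested rank.
This takes $O((1/\eps)\log n)$ space deterministically \cite{GK}, and $O((1/\eps)\log\log(P/\eps\delta))$ space with failure probability $\delta/P$ \cite{KLL}.
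Take $\eps=(\Lambda/n)^{1/P}$, so that the smaller of the two bounds is $O(\Lambda/\eps)$.
In each of the first $P-1$ passes, sketch the live items and count the items up to the lower filter.
Then request the ranks $\lfloor\eps m\rfloor+1$ below and above the target, where these exist, and use the answers as new filters.
This leaves $O(\eps m+1)$ live items.
The last pass stores the remaining $O(n\eps^{P-1})=O(\Lambda/\eps)$ items, and aborts if there are more.

For the lower bound, fix $h$ and the initial configuration in the proof of Theorem~\ref{thm:lb}.
The input on which the algorithm errs is determined by the gap chosen in each call of Lemma~\ref{lem:gap}, recursive calls included, by the index $j$, and by one more bit.
There are fewer than $\sum_iT_i\le2T_1$ calls, each with at most $n^2$ possible gaps, and $T_1\le4^{hP}$.
So this input belongs to a family of at most $n^{5\cdot4^{hP}}$ inputs that does not depend on the algorithm.
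If $\delta<n^{-5\cdot4^{hP}}$, some setting of the coins is correct on the whole family.
Equation~\ref{eq:lb} then holds for the randomized algorithm as well.

Our assumption on $\delta$ gives $\log(1/\delta)/\log n\ge\sqrt{\log(1/\delta)}$.
For large $n$, the condition $\delta<n^{-5\cdot4^{hP}}$ is therefore met whenever $h\le(\log\log(1/\delta))/5P$.
The case $h=1$ gives $\log S=\Omega(\log n)$.
We may then take $h=\lfloor\min\{\frac12\log S,\ (\log\log(1/\delta))/5P\}\rfloor=\Omega(\Lambda)$, and Equation~\ref{eq:lb} gives the claim.
\end{proof}

\section{Discussion}
Theorem~\ref{thm:tight} is tight up to a constant factor for each fixed $P$.
It does not cover larger failure probabilities, and when $P$ grows with $n$ the deterministic bounds can differ by a factor of order $P$.

We do not claim that the constant space algorithm is optimal.
Its running time is a factor of $\log n$ above the lower bound of \cite{Chan}.
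Its number of passes is $O(\log^{29}n)$ with the parameters above, which we have not optimized, against the lower bound $\Omega(\log n)$ of \cite{MP}.
The main question left is whether deterministic selection in $O(1)$ words can match the randomized time $O(n\log\log n)$.

\end{document}
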